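\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\sA}{\mathscr{A}}\newcommand{\sB}{\mathscr{B}}\newcommand{\sC}{\mathscr{C}}
\newcommand{\sH}{\mathscr{H}}\newcommand{\sK}{\mathscr{K}}\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}\newcommand{\sP}{\mathscr{P}}\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sS}{\mathscr{S}}\newcommand{\sZ}{\mathscr{Z}}
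\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\title{The shape of sextic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the shapes of the rings of integers of $S_6$ sextic fields of any given signature, ordered by discriminant, are equidistributed in the space of lattices of rank five. This is the degree six case of a conjecture of Bhargava and Harron. The equidistribution holds jointly with the shape of a resolvent lattice in the twin sextic field. In place of a prehomogeneous vector space, the proof uses Hermitian matrices, pure spinors and periodic orbits of semisimple groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $n$, with ring of integers $O$ and discriminant $D$. The embeddings $\sigma:K\to\bC$ give $O$ the Euclidean norm $|x|^2=\sum_\sigma|\sigma(x)|^2$. The vector $1$ is always short, and we remove it by passing to $W=O/\zed$ with the quotient norm. The \emph{shape} $\Lambda(W)$ is the similarity class of this lattice, a point of
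\[
\sS_{n-1}=\GL_{n-1}(\zed)\backslash\GL_{n-1}(\bR)/\mathrm{GO}_{n-1}(\bR).
\]
We give this space its Haar probability measure.

Terr \cite{T97} for $n=3$, and Bhargava and Harron \cite{BH16} for $n=4,5$, proved that the shapes of $S_n$ fields of given signature are equidistributed when the fields are ordered by discriminant. Bhargava and Harron conjectured the same for every $n$. For $n=4$, Hough \cite{H17} paired the shape with that of the cubic resolvent ring and studied the cuspidal Weyl sums of the pair. We prove the conjecture for $n=6$, in joint form and for all test functions.

The resolvent in degree six comes from the outer automorphism of $S_6$. Let $\tau\subset\bQ^6$ be the hyperplane of sum zero, on which $S_6$ acts by permuting coordinates through an outer automorphism. A \emph{covariant} is an $S_6$-equivariant polynomial map $F:\bQ^6\to\tau$ with integer coefficients. The \emph{resolvent lattice} $T\subset\bC^6$ of a sextic field $K$ is spanned by the vectors $F(\sigma_1\theta,\dots,\sigma_6\theta)$, with $F$ a covariant and $\theta\in O$. It has rank five, and consists of integers of trace zero in the twin of $K$.

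\begin{theorem}\label{main}
Let $0\le i\le3$ and let $\phi$ be a bounded continuous function on $\sS_5\times\sS_5$. As $K$ runs over isomorphism classes of $S_6$ sextic fields with $i$ complex places,
\[
\lim_{X\to\infty}\frac1X\sum_{|D|\le X}\phi(\Lambda(W),\Lambda(T))=c_i\int_{\sS_5\times\sS_5}\phi,
\]
where
\[
c_i=\frac1{2^{i+1}\,i!\,(6-2i)!}\prod_p\left(1+p^{-2}+p^{-3}-2p^{-5}-p^{-6}\right).
\]
The same holds when $K_p=K\otimes\bQ_p$ is prescribed at finitely many primes, the factor at such a prime being replaced by $(1-p^{-1})|D(K_p)|_p/|\Aut K_p|$.
\end{theorem}

The constant is the one conjectured by Bhargava \cite{B07} for the number of these fields. We obtain no rate of convergence. The lattice $T$ can be smaller than the lattice of all trace zero integers in the twin field, and we make no claim about the latter.

\subsection{History and discussion of method}
The results for $n\le5$ rest on parametrizations of rings by orbits in prehomogeneous vector spaces, and on the resulting counts of fields \cite{B05,B10}. There is no such space for $n=6$. In higher degree, shapes have been studied in explicit families, such as pure sextic fields \cite{JKRR} and tame abelian fields \cite{R26}.

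We add one vector to the ring and parametrize the pair, in two ways. A vector $v\in T$ realizes $W$ as a space of Hermitian $3\times3$ matrices over a quadratic ring. The underlying geometry is that of six points in the plane, due to Coble \cite{DO88,HMSV}, and of Segre's determinantal cubic threefolds \cite{HT10}. A vector $\omega\in W^*$ turns the multiplication table into a quaternary quadratic form and a pure spinor. Over $\bC$, and for a nondegenerate form, this appearance of the spinor variety was found by Ranestad and Schreyer \cite{RS13}.

In both models we must count points of a flag variety in a varying lattice, at a height where a typical lattice has a bounded number of them. The lattices lie on periodic orbits of a semisimple group, so the count can be made on average, by the theorems of Mozes and Shah \cite{MS95} and of Einsiedler, Margulis and Venkatesh \cite{EMV}. Here we follow the strategy of Eskin and Oh \cite{EO06}. The spinor model gives the main term.

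The main difficulty is to show that few fields have $W$ or $T$ far in the cusp. For this we take the added vector to be short. The spinor model then gives a saving when $W$ is much more skew than $T$, and the Hermitian model in the opposite case. The two ranges are joined by a Hecke neighbor argument, in the spirit of the inequalities of Eskin, Margulis and Mozes \cite{EMM}.

\section{The space of sextic rings}

Varieties are defined over $\bQ$. An open subset of a smooth variety or stack is \emph{big} if its complement has codimension at least two. By Hartogs' theorem, a section of a bundle of affine varieties over a big open set extends to the whole space. The constructions of this section are valid over $\zed[1/N]$ for an integer $N$ divisible by $30$, which we enlarge finitely often. Primes not dividing $N$ are called \emph{large}. The remaining places, including $\infty$, are called \emph{special}.

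Let $\sB$ be the variety of commutative algebra structures $R$ on $k\cdot1\oplus k^5$, with $k^5$ of trace zero, which are monogenic over $\bar k$. Put $W=R/k$. A point of $\sB$ with a generator is the same as a monic sextic with a basis of $W$. Hence $\sB$ is smooth and irreducible, and $D=0$ is a reduced irreducible divisor with complement $\GL_5/S_6$. Maximal orders give points of $\sB(\zed_p)$ for large $p$. Let $\sC=[\sB/\SL_5]$ be the stack of pairs $(R,e)$, with $e$ a generator of $\det W$. For $R=k^6$ we write $\sqrt D$ for the ratio of $e$ to the standard generator.

By Chevalley's theorem, the covariants form a free module of rank five over the symmetric polynomials. They are closed under polynomial substitution, so they define a vector bundle $T$ on $\sB$, independently of the choice of generator. A transposition has eigenspaces $\tau^+,\tau^-$ of dimensions $2,3$. \'Etale locally at the generic point of $D=0$,
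\begin{equation}\label{Tlocal}
T=\tau^+\oplus\sqrt D\,\tau^-.
\end{equation}
Thus, if $dv_0$ is the standard volume form on $\tau$, then $dv=D^{-3/2}dv_0$ is a volume form on $T$ over $\sC$. For a sextic field, $W$ and $T$ have covolumes $\asymp|D|^{1/2}$ and $\asymp|D|^{3/2}$.

We write $\sM$ for the stack of triples $(R,e,v)$ with $0\ne v\in T$, in the Hermitian model, or of triples $(R,e,\omega)$ with $0\ne\omega\in W^*$, in the spinor model. It carries the volume form $dD\wedge dv$ or $dD\wedge d\omega$. A regular function on $\sM$ which is invariant under rescaling both $e$ and the vector is constant, since the regular functions on $\sC$ are the polynomials in $D$.

\subsection{Hermitian matrices}
Let $I$ be the Igusa quartic on $\tau$, a rational multiple of $4\sum v_i^4-(\sum v_i^2)^2$ to be fixed below. Identify $\tau\otimes\mathrm{sgn}$ with the span of the permutations of $(x_1-x_2)(x_3-x_4)(x_5-x_6)$. We use the following classical facts \cite{DO88,HMSV,I64}.

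\begin{enumerate}
\item The threefold $I=0$ is singular exactly along the fifteen lines $\bP(\tau^+)$. It is a finite quotient of $\bP^3$, so it and its affine cone have canonical singularities. The coefficients of the monomials $x_ix_jx_k$ define ten hyperplanes. Each is tangent to the threefold all along its intersection with it, and contains two disjoint singular lines.
\item Let $a,b$ be $3\times6$ matrices of rank three with $ab^t=0$. Their columns are associated sets of six points in $\bP^2$, and their minors satisfy $p_S(b)=\pm\eta\,p_{S^c}(a)$ for a scalar $\eta$. Put $M(x)=a\diag(x)b^t$. Then
\[
\det M(x)=\sum_{|S|=3}p_S(a)p_S(b)\prod_{i\in S}x_i
\]
lies in $\tau\otimes\mathrm{sgn}$. Let $q(a)$ be the determinant of the six products of rows of $a$. The coefficients of $\det M$, together with $\eta^2q(a)$, generate the invariants of six points in $\bP^2$. They exhibit the moduli space as the double cover of $\bP^4$ branched along $I=0$, and association is the covering involution. Away from the singular lines the configurations are stable. Those over smooth points of $I=0$ lie on a unique conic and are self-associated.
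\end{enumerate}

Write $x^\sharp$ for the adjugate of a $3\times3$ matrix and $x\times y$ for its polarization. Put
\[
\Phi(x;y_1,y_2,y_3)=\frac{\tr(x^\sharp y_1x^\sharp y_2x^\sharp y_3)-\tr(x^\sharp y_2x^\sharp y_1x^\sharp y_3)}{\det x}.
\]
This is a polynomial, since the traces agree when $x^\sharp$ has rank one. It is alternating in the $y_i$, invariant under $\SL_3\times\SL_3$, and changes sign under transposition.

\begin{lemma}
Let $R=k^6$ and let $M$ be as above. Then
\begin{equation}\label{table}
\Phi(Mx;My_1,My_2,My_3)\,e=s\cdot x\wedge x^2\wedge y_1\wedge y_2\wedge y_3,
\end{equation}
where $s$ is a fixed nonzero rational multiple of $\sqrt D\,\eta^2q(a)$.
\end{lemma}

\begin{proof}
Let $\varepsilon_i$ be the idempotents. For general $a,b$, choose bases with $M\varepsilon_i=E_{ii}$ for $i\le3$. We have $\Phi(m;E_{11},E_{22},E_{33})=\pm(m_{12}m_{23}m_{31}-m_{13}m_{32}m_{21})$. With $m=Mx$ this is a cubic in $x_4,x_5,x_6$. It vanishes if two of them agree, since $m$ is then a diagonal matrix plus one of rank at most one. So it is a multiple of their Vandermonde determinant. This proves \eqref{table} for each triple of idempotents, with some constant. The constants agree, because $\sum\varepsilon_i=0$ in $W$ and the four Vandermonde determinants in triples of four variables satisfy only one linear relation.

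The common constant is an invariant of degree two which is odd under association, hence a multiple of $\eta^2q(a)$. The multiple is nonzero, because a general five-dimensional space of matrices is spanned by six matrices of rank one, and so arises from some $a,b$.
\end{proof}

Put $v=\sqrt D\det M\in\tau$, and normalize $I$ so that $s^2=I(v)/D$. By \eqref{Tlocal}, the function $d=I(v)/D$ is regular on $\sM$.

For any $d$, including $0$, let $J_d$ be the space of Hermitian matrices over the quadratic algebra $k[\sqrt d]$. Writing them as $m+\sqrt d\,m'$, with $m$ symmetric and $m'$ skew, identifies $J_d$ with $k^9$. On $J_d$, $\Phi$ is divisible by $\sqrt d$. The map $x\mapsto x\wedge x^2$ determines linearly the multiplication of trace zero elements modulo constants, and the trace then determines the constants. So \eqref{table} with $s=\sqrt d$ attaches to $x_1,\dots,x_5\in J_d$ a multiplication table $(c_{ij}^k)$, polynomial in $d$ and the $x_i$. It is associative because it is so generically. Under $g\in\GL_5$ it transforms by change of basis followed by multiplication by $\det g$. We call this the \emph{twisted action}.

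Let $H_d\subset G=\SL_9$ be the group of maps $x\mapsto\lambda gx\bar g^t$ which preserve $\det x$. For $d\ne0$ it is a form of $(\SL_3\times\SL_3)/\mu_3$, and $H_0=\SL_3\ltimes\mathfrak{sl}_3$. It is the stabilizer of the cubic forms $\det$ on $J_d$ and $d\cdot\det$ on $J_d^*$. So the spaces $\sZ_d=G/H_d$ form a smooth separated family $\sZ$ over the $d$-line, with invariant volume forms $\mu_d$. We give $\sZ$ the product of $\mu_d$ and the differential of $d$. Let $P\subset G$ be the stabilizer of a decomposable $5$-vector.

\begin{proposition}\label{herm}
There is an extension of vector bundles $0\to W\to\sN\to\wedge^2T\to0$ on $\sC$ with the following property. On $\sM$, let $J\subset\sN$ be the preimage of $v\wedge T$, and let $\sP$ be the $P$-torsor of unimodular bases of $J$ which extend a unimodular basis of $W$. Over a big open set $\sM^\circ$, there is a $P$-equivariant open immersion of $\sP$ in $\sZ$ which respects $d$ and, up to a constant, the volume forms. The set $\sM^\circ$ contains all points with $D\neq0$ and $v$ off the singular lines.
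\end{proposition}

\begin{proof}
\emph{Step 1: a chart.} Consider tuples $(R,e,d,\psi,a_1,a_2,a_3)$, where $\psi$ generates the dual of $R$ as an $R$-module, the $a_i$ span a rank three summand of $R[\sqrt d]$ over $k[\sqrt d]$, and $\psi(a_i\bar a_j)=0$. They form a space smooth over $\sC\times\bA^1$. Define $M:W\to J_d$ by $M(x)=(\psi(xa_i\bar a_j))$. When $Dd\ne0$ this is the situation of the lemma.

The vector $v$ is a regular section of $T$. Indeed, near the generic point of $D=0$ the coordinates on $R$ are $(x_1-x_2)/\sqrt D$, $x_1+x_2$, $x_3,\dots,x_6$. The cubic $\det M$ is linear in each $x_i$, so its coefficients have at most a simple pole in $\sqrt D$, and \eqref{Tlocal} applies. By \eqref{table}, $s/\sqrt d$ is regular. A hyperbolic basis of $R[\sqrt d]$ extending the $a_i$ has determinant $\pm1/(\eta\sqrt D)$. Hence $s$ is a unit times the determinant of the six products $a_ia_j$ in $R[\sqrt d]$.

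Restrict to the open set where $M$ is injective, $v\ne0$ and $s/\sqrt d\ne0$. By rescaling $\sqrt d$, this set is the product of $\bG_m$ and the locus $\sA$ where $s=\sqrt d$. Let $\sM^\circ$ be the image of $\sA$ in $\sM$. It contains the locus $Dd\ne0$, by (2).

It also contains the smooth points of $I=0$ with $D\ne0$. For these take $d=0$ and $a=a^0+\sqrt d\,a'$, with $a^0$ self-associated. The symmetric matrix $\psi(a'_ia^0_j)$ is arbitrary, and $s/\sqrt d\ne0$ if it pairs nontrivially with the conic.

Finally $\sM^\circ$ meets $D=0$. Take $d=1$ and a generator $\theta$ of nonzero trace, and let the first components of the $a_i$ span $A=\langle1,\theta,\theta^3\rangle$. Then $\Sym^2A\cong R$, so $s\ne0$ and $v\ne0$. Moreover $xA\subset A$ only for scalar $x$, so $M$ is injective.

\emph{Step 2: the quotient.} For $u\in J_d$, move the $a_i$ with velocities satisfying $\psi(\dot a_i\bar a_j)=\sqrt d\,u_{ij}$, and put $\rho(u)=v\wedge\dot v/d$. The velocities are unique modulo the span of the $a_i$, so $\rho$ is well defined, and it kills $M(W)$. It is regular, since for $d=0$ the motion can be taken to fix $a^0$, and hence $v$.

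When $Dd\ne0$, $\rho:J_d/W\to v\wedge T$ is the derivative of the double cover in (2), so it is an isomorphism. Its determinant is a unit on that locus, and thus a monomial in $D$ and $d$. The two scalings act as follows, where the spaces $J_d$ are identified so as to leave $M$ unchanged.
\[
\begin{array}{c|ccccc}
&v&\sqrt d&\rho&\text{generator of }\det J_d&\text{of }\det W\otimes\det(v\wedge T)\\\hline
\psi\mapsto\lambda\psi&\lambda^3&\lambda^6&1&\lambda^9&\lambda^9\\
e\mapsto\lambda e&\lambda&\lambda&\lambda&\lambda^3&\lambda^7
\end{array}
\]
So the determinant is constant, and we absorb the constant in the volume form of $v\wedge T$. Thus $\rho$ is an isomorphism everywhere on $\sA$.

It follows that $\sA\to\sM$ is smooth. For $d\ne0$, the motions above and the scaling of $\psi$ move $v$ in all directions. For $d=0$, the motions with $\psi(\dot a_i\bar a_j)=m'$ skew have $v\wedge\dot v=\rho(\sqrt d\,m')$. With the scaling they give four directions tangent to $I/D=0$, and varying $d$ gives a fifth. Hence $\sM^\circ$ is open, and it is big.

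\emph{Step 3: the extension.} Let $\Theta$ be the tangent bundle of $\sB$. For $u\in J_d$ and $\omega\in W^*$, let $\kappa(u)(\omega)\in\Theta$ be the derivative of the multiplication table when $M$ moves with velocity $\omega\otimes u$. For $u=w\in W$ this is the twisted action of $\omega\otimes w$, which is defined on all of $\sB$.

The resulting map $W\to\Hom(W^*,\Theta)$ is injective on every fiber. Indeed, the index form $\iota(x)=x\wedge\dots\wedge x^5/e$ is nonzero and has degree ten in the table. A vector $w$ in the kernel would satisfy $9\omega(w)\iota(x)+\omega(x)\partial_w\iota(x)=0$ for all $\omega$, which forces $w=0$.

So $\kappa\rho^{-1}$ is a map of vector bundles $v\wedge T\to\Hom(W^*,\Theta)/W$. It descends to $\sM^\circ$, since it does so generically by (2), and it extends to $\sM$. It is invariant under scaling $v$. Every homomorphism from $v\wedge T=T_{\bP^4}(-2)$ to the trivial bundle on $\bP^4$ is the restriction of a unique linear form on $\wedge^2T$. So our map comes from a map $\wedge^2T\to\Hom(W^*,\Theta)/W$ on $\sC$. Let $\sN$ be the pullback of the extension $\Hom(W^*,\Theta)$. Then $(\kappa,\rho)$ identifies $J_d$ with $J$ on $\sA$.

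\emph{Step 4: the immersion.} This identification gives a rational map from $\sP$ to $\sZ$. It is regular over $\sM^\circ$, because it is so on the smooth cover $\sA$. It is birational, because five general matrices determine $(R,e,v)$ and the generic stabilizers are trivial.

The volume form on $\sZ/P$ has degree $9$ in the $5$-vector $M(e)$. It is multiplied by $c^{2-15+8}=c^{-5}$ when $\sqrt d$ is multiplied by $c$ with the matrices fixed. The three exponents come from $d$, from the cone of $5$-vectors, and from $H_d$. So the two scalings multiply it by $\lambda^{15}$ and $\lambda^4$, as they do $dD\wedge dv$. The ratio of the forms is therefore a nonzero constant. Thus the map is \'etale and birational, hence an open immersion.
\end{proof}

\subsection{Pure spinors}
Given $(R,e,\omega)$, let $V=\ker\omega\subset W$, with its induced volume form. Put $Q(x,y)=\omega(xy)$ on $V$ and $d=\det Q$. Choose $z_0\in R$ with $\omega(z_0)=1$ and $\omega(z_0^2)=0$, and lift $V$ to the orthogonal complement of $\langle1,z_0\rangle$ for the form $\omega(xy)$. For $x,y\in V$ write
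\[
xy=B(x,y)+C(x,y)+Q(x,y)z_0,\qquad C(x,y)\in V.
\]
Let $\sQ$ be the variety of quaternary forms of rank at least three. For $Q\in\sQ$, let $\widehat E(Q)$ be the space of maps $C:\Sym^2V\to V$ such that $Q(C(x,y),x')$ is symmetric. A change of $z_0$ adds $Q(x,y)u+Q(u,x)y+Q(u,y)x$ to $C$, for some $u\in V$. Put $E(Q)=\widehat E(Q)/V$.

For $d\ne0$, $E(Q)$ is the space $\sH$ of harmonic cubics, which is the representation $\Sym^3\boxtimes\Sym^3$ of $\SL_2\times\SL_2$. Through $\SL_2\times\SL_2\subset\Spin_5\times\Spin_5\to\Spin_{10}$, it is a half-spin representation. Consider the curvature tensor
\begin{equation}\label{curv}
Q(C(x,y),C(x',y'))-Q(C(x,y'),C(x',y)).
\end{equation}
Its two Weyl components lie in $\Sym^4\boxtimes1$ and $1\boxtimes\Sym^4$. Both are nonzero for the cubic $\Re(x_1+ix_2)^3$. Each of these representations occurs once in $\sH\otimes\sH$, so the Weyl components are the ten quadrics defining the cone of pure spinors.

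Associativity says that \eqref{curv} is, up to sign, the Kulkarni--Nomizu product of $B$ and $Q$. Hence $C$ is pure and determines $B$. The symmetry of
\[
\omega(xyx'z_0)=B(C(x,y),x')+Q(x,y)\omega(x'z_0^2)
\]
then determines $\omega(x'z_0^2)$. This gives multiplication by $V$, which generates $R$. So $(Q,C)$ determines $R$, by formulas regular for $d\ne0$.

Near a form of rank three we may take $Q=\diag(1,1,1,d)$ \'etale locally. Use orthonormal coordinates, which involve $\sqrt d$. Then $\widehat E(Q)$ is spanned by the cubic monomials of degree $0,1,2,3$ in $x_4$, multiplied respectively by $1,d^{1/2},1,d^{-1/2}$. If $\sH_j\subset\sH$ is the $\SO_3$-constituent of dimension $2j+1$, it follows that
\begin{equation}\label{Elocal}
E(Q)=d^{-1/2}\sH_0\oplus(\sH_1\oplus\sH_3)\oplus d^{1/2}\sH_2.
\end{equation}
Under $\SO_3$ the vector representation of $\Spin_{10}$ is $\Sym^4\otimes k^2$. The commuting $\SO_2$ has three weight spaces in $\sH$, of dimensions $1,10,5$. These must be the three summands of \eqref{Elocal}. So the pure cone extends to an \'etale locally trivial bundle of spinor cones over $\sQ$.

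Its structure group is $\bG_m\cdot\Spin_{10}$. This reduces to $\Spin_{10}$, compatibly with $\SL_4$, since line bundles on $\sQ$ are trivial and units are constant. Let $\sZ$ be the variety of forms $Q\in\sQ$ with a spin frame of $E(Q)$. The group $G=\SL_4\times\Spin_{10}$ acts, and for $d\ne0$ we have $\sZ_d=G/\SO(Q)$. The form $dQ$ and Haar measure give volume forms on $\sZ$ and $\mu_d$ on $\sZ_d$. By \eqref{Elocal} a generator of $\det E(Q)$ has degree $16$ in $Q$. So multiplying $Q$ and the frame by the same scalar defines a \emph{dilation} of $\sZ$.

Let $P$ be the product of $\SL_4$ and the stabilizer $\SL_5\ltimes\wedge^2$ of a pure spinor. Let $L$ be the Lagrangian subspace of the vector representation attached to this spinor.

\begin{proposition}\label{spin}
Let $\sM^\circ$ be the big open set where $Q\in\sQ$. There is a $P$-torsor $\sP$ on $\sM$ whose restriction to $\sM^\circ$ is an open subset of $\sZ$, compatibly with $d$ and, up to a constant, the volume forms. There is an isomorphism $\bP(T)\cong\bP(L^*)$ on $\sM$. The multiplication table is a regular function of $Q\in\sQ$ and of a lift to $\widehat E(Q)$ of a nonzero pure spinor.
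\end{proposition}

\begin{proof}
On $\sM^\circ$ the spinor $C$ is nonzero. Otherwise we could choose $z_0$ with $C=0$. Then associativity gives $B=0$ and $Vz_0=z_0^2=0$, and $R$ is not monogenic. So we have a map $\sM^\circ\to\sZ/P$, which is birational since both sides have dimension six.

Scaling $\omega$ by $\lambda$ multiplies $Q$ by $\lambda^{3/2}$ and the spin coordinates of $C$ by $\lambda^{-5/4}$. The scaling $(e,\omega)\mapsto(\lambda^5e,\lambda^{-1}\omega)$ is dilation by $\lambda$. The invariant volume form on the pure cone has degree $8$. So the two scalings multiply the form on $\sZ/P$ by $\lambda^5$ and $\lambda^{10}$, as they do $dD\wedge d\omega$. As before, the forms agree up to a constant and the map is an open immersion. Its image meets the irreducible divisor $d=0$, so the last assertion follows from Hartogs' theorem.

It remains to extend the torsor. Take $\omega$ to be the fifth coordinate. By the twisted action, the table of five Hermitian matrices has $c_{ij}^5$ independent of $x_5$, and $c_{ij}^k$ linear in $x_5$, for $i,j,k\le4$. So as $x_5$ varies, $Q$ is fixed and $C$ moves in a linear subspace of the pure cone. The spaces $J$ span $\sN$. Evaluation at $\omega$ therefore maps $\sN$ to the tangent space $E_1$ of the cone at $C$, and it sends $w\in W$ to $\omega(w)C$. The induced map
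\begin{equation}\label{tangent}
\wedge^2T\to E_1/C=\wedge^2L^*
\end{equation}
sends decomposable vectors to decomposable vectors.

This map is injective when $Dd\ne0$. Indeed, under $\kappa(u)(\omega)$ the line of the idempotent $\varepsilon_i$ moves with velocity $\omega(\varepsilon_i)y_i$, where $y_i\in W/\varepsilon_i$ is determined by $M\varepsilon_i\times(u+My_i)=0$. All $\omega(\varepsilon_i)$ are nonzero, and $(Q,C)$ determines the ring. So the kernel of \eqref{tangent} lies in that of the $A_6$-equivariant map $\wedge^2T\to(\bigoplus W/\varepsilon_i)/W$ given by the $y_i$. The latter map is nonzero, since $x\times u=0$ with $x$ invertible implies $u=0$. It is injective because $\wedge^2\tau$ is irreducible under $A_6$.

The determinant of \eqref{tangent} has weight $10-10$ under the first scaling. Under the second it has weight $60-50-10$, the terms coming from $\det\wedge^2T$, $\rho^{-1}$ and $\omega$. So it is constant, and \eqref{tangent} is an isomorphism on $\sM^\circ$. Since it preserves the Grassmann cones, it gives $\bP(T)\cong\bP(L^*)$.

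Thus $E_1$ is the pushout of $\sN$ along $\omega$, which is defined on all of $\sM$. The reduction of $(E_1,C)$ to the group $\SL_5\ltimes\wedge^2$ is a section of a bundle with affine fiber $\GL_{10}/\SL_5$. It extends to $\sM$, and so does the isomorphism of projective bundles.
\end{proof}

In both models we rescale the volume forms to agree. At a large prime, a short vector need not reduce into $\sM^\circ$. The next lemma deals with such primes.

\begin{lemma}\label{open}
In both models the rational action of $G$ on $\sP$ is regular near $\{1\}\times\sP$. Hence, for large $p$ and $z\in\sP(\zed_p)$, at least half of all $g\in G(\zed_p)$ have $gz\in\sP(\zed_p)$.
\end{lemma}

\begin{proof}
Let $f$ be a regular function on an affine open subset $U$ of $\sP$. The polar divisor of $f(gz)$ misses the part of $\{1\}\times U$ over $\sM^\circ$, which is big. So it misses $\{1\}\times U$. This proves regularity wherever $\sP$ is a scheme. That is so in the Hermitian model. In the spinor model it is so where $Q\ne0$: if $Q(x,x)\ne0$, then $x^2$ provides a fifth basis vector of $W$.

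The locus $Q=0$ has codimension four, since a monogenic algebra has finitely many subalgebras of codimension one. Let $\sP'$ be the variety obtained by choosing the fifth basis vector, a $\bG_a^4$-torsor over $\sP$. Near $\{1\}\times\sP'$, the map from $G\times\sP'$ to $\sP$ is defined outside codimension four. On the complement of such a set in a smooth affine variety, $\bG_a^4$-torsors are trivial. So the map lifts locally to $\sP'$. The multiplication table extends by Hartogs' theorem, and is monogenic near $g=1$. The frame then extends in the same way.

Finally, the exceptional $g$ lie modulo $p$ in a proper subvariety of bounded degree.
\end{proof}

\subsection{Maximality and irreducibility}

\begin{lemma}\label{subrings}
Let $p$ be large and let $O_p$ be the maximal order in an \'etale sextic $\bQ_p$-algebra. Then $\sum_{R\ne O_p}[O_p:R]^{-2}\ll p^{-9/8}$, the sum being over orders.
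\end{lemma}

\begin{proof}
Write $R=\langle1,p^{a_1}e_1,\dots,p^{a_5}e_5\rangle$, with $1,e_1,\dots,e_5$ a basis of $O_p$ and $a_1\le\dots\le a_5$. Put $b=a_5-a_2-a_3$ and $n=a_3-2a_2$. There are $O(p^{4a_5+2a_4-2a_2-4a_1})$ lattices of this type. They contribute $O(p^{2b-2a_2}\pi)$, where $\pi$ is the probability, for a random basis, that every $c_{ij}^k$ is divisible by $p^{a_k-a_i-a_j}$.

If $n\ge1$, then $\langle1,e_1,e_2\rangle$ is a ring modulo $p^n$, so $1\wedge e_1\wedge e_1^2\wedge e_1^3\equiv0$. This expression has degree six and is nonzero modulo $p$, since $O_p$ is monogenic. Hence $\pi\ll p^{-n/6}$. Also, modulo $p$, either $e_2\in\langle1,e_1,e_1^2\rangle$ or $e_1$ satisfies a quadratic equation. The latter elements form a set of dimension at most four. Hence $\pi\ll p^{-2}$.

Suppose that $b\ge1$, and let $\omega$ be the coefficient of $e_5$. Let $p^{c_1}\mid\dots\mid p^{c_4}$ be the elementary divisors of $Q$ and let $k=\sum c_i$. Then $\omega$ generates $\mathfrak aO_p^*$ for an ideal $\mathfrak a\not\subset pO_p$ of norm $p^k$. Evaluation at $1$ is surjective on $\mathfrak aO_p^*$, so a given $k$ has probability $O((k+1)^5p^{-k})$.

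We have $Q(e_i,e_j)\equiv0\bmod p^b$ for $i\le2$ and $j\le3$. So $\langle e_1,e_2\rangle$ has a basis $y,x$ with $y$ in the kernel of $Q$ modulo $p^b$. In particular $c_4\ge b$. There are $O(p^{k-c_4})$ such lines $y$ modulo $p^b$, and each lies in $\langle e_1,e_2\rangle$ with probability $O(p^{-2b})$. Then $Q(x,e_3)\equiv0$ has probability $O(bp^{c_1-b})$. Since $3c_1\le k-c_4$, taking weights $1/4$ and $3/4$ gives
\[
\min(p^{-k},p^{-3b-c_4+c_1})\le p^{-9b/4-c_4}.
\]
As $c_4\ge\max(b,k/4)$, summing over $k$ gives $\pi\ll b^{O(1)}p^{-13b/4}$.

The nontrivial types with $b\le0$ have $a_2\ge1$ or $n\ge1$, and contribute $O(p^{-2})$. For $b\ge1$, combine the last bound with $\min(1,p^{-n/6})$, using weights $25/26$ and $1/26$. Each type then contributes $\ll b^{O(1)}p^{-9b/8-2a_2-\max(n,0)/156}$, and the sum is $O(p^{-9/8})$.
\end{proof}

An $S_6$ field with $|D|\asymp X$ has \emph{type} $(w,t)$ if the successive minima of $W$ and $T$ are $\asymp X^{1/10}e^{w_i}$ and $\asymp X^{3/10}e^{t_i}$. Here $w$ and $t$ are nondecreasing vectors of sum zero. Their entries are $O(\log X)$, so $O(\log^8X)$ types cover all fields.

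\begin{lemma}\label{irred}
Let $K$ be an $S_6$ field of type $(w,t)$. No nonzero $v\in T$ lies on one of the fifteen lines or ten hyperplanes. The form $I$ does not vanish on any sublattice of $T$ of rank two. Moreover $e^{t_5}\ll X^{1/10}$.
\end{lemma}

\begin{proof}
The Galois group permutes the lines and the hyperplanes transitively, which proves the first claim. A rational line in $I=0$ therefore meets each of the hyperplanes in a single point. This point is singular, since otherwise the hyperplane would be the tangent space there and would contain the line. So the line meets one singular line, and hence all fifteen. It then has two points in one hyperplane, a contradiction.

The gradient of $I/D$ at a shortest vector of $T$ is nonzero and has bounded denominator. So $X^{1/5}e^{3t_1+t_5}\gg1$. By \eqref{Tlocal}, the Segre cubic $D\sum\xi_i^3$ has bounded denominator on $T^*$. Its ten nodes are permuted transitively, so its gradient at a shortest vector of $T^*$ is nonzero. So $X^{1/10}e^{-2t_5-t_1}\gg1$. Multiply the first inequality by the cube of the second.
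\end{proof}

\section{Lattices and periodic orbits}

In the next two lemmas all lengths lie between $X^{-O(1)}$ and $X^{O(1)}$. We write $x_+=\max(x,0)$.

\begin{lemma}\label{fiber}
\emph{(a)} Suppose that a lattice has a primitive sublattice with minima $\asymp e^{w_i}$, and that the quotient has minima $\asymp e^{u_j}$. Then it has $\ll\exp\sum_{i,j}(w_i-u_j)_+$ primitive sublattices with minima $\asymp e^{w_i}$.

\emph{(b)} A sum of $n$ hyperbolic planes over $\zed$, normed by a majorant of its quadratic form, has $\ll X^\epsilon\exp\sum_{i<j}(m_i+m_j)_+$ primitive Lagrangians with minima $\asymp e^{m_i}$.
\end{lemma}

\begin{proof}
(a) There are $\ll\exp(\sum_l(w_i-w_l)_++\sum_j(w_i-u_j)_+)$ vectors of length $O(e^{w_i})$. Each sublattice in question has $\gg\exp\sum_{i,l}(w_i-w_l)_+$ bases with these lengths.

(b) If such a Lagrangian $L$ exists, the lattice is an extension of $L^*$ by $L$. So it has $\ll\exp\sum_{j\ge1}(m_1+m_j)_+$ vectors of length $O(e^{m_1})$. By induction, passing to $y^\perp/y$, it suffices to remove the term $j=1$ when counting the first minima $y$ of the Lagrangians.

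In a reduced hyperbolic basis, $y$ satisfies $\sum a_ib_i=0$ with $|a_i|\ll A_i$, $|b_i|\ll B_i$ and $A_iB_i=e^{2m_1}$. If some $a_ib_i\ne0$, the other coordinates determine this pair up to $O(X^\epsilon)$ choices. This saves $e^{2m_1}\gg1$, as required.

Otherwise $y$ lies in one of $2^n$ coordinate Lagrangians $F$. Fix one such first minimum $y_0\in F$, belonging to $L_0$. The number of vectors of length $O(e^{m_1})$ in $F$ is at most a constant times their number in $F/y_0\subset y_0^\perp/y_0$. The last lattice is an extension of $(L_0/y_0)^*$ by $L_0/y_0$, which gives the required bound.
\end{proof}

For a lattice $\Lambda$ of covolume one, let $\alpha(\Lambda)$ be the largest inverse covolume of a sublattice. It equals $\alpha(\Lambda^*)$, and is comparable to the number of vectors in the unit ball.

Let $\ell\asymp\log^2X$ be prime. We consider two structures on $\Lambda\otimes\zed_\ell$. In the \emph{quadratic case} it is a unimodular quaternary quadratic lattice, its neighbors are the Kneser neighbors, and we put $a=2$. In the \emph{Hermitian case} it is the lattice of Hermitian forms on a free module of rank three over an unramified quadratic algebra. A neighbor is obtained by passing to the preimage of a plane modulo $\ell$ and rescaling to covolume one, and we put $a=6$.

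\begin{lemma}\label{hecke}
Let $\xi\in\Lambda$ be primitive of length $\asymp\delta\le1$, and of rank at least two modulo $\ell$ in the Hermitian case. Suppose that $\alpha(\Lambda)\ll\alpha_0$, where $\alpha_0\ge1/\delta$. For some $n=n(\delta,\ell)$ divisible by three, there are $\gg\delta^{-a}$ chains of $n$ neighbors from $\Lambda$, each ending in a lattice $\Lambda'$ with a marked vector $\xi'$, such that
\[
|\xi'|\ll X^\epsilon,\qquad\alpha(\Lambda')\ll X^\epsilon\alpha_0\delta.
\]
The pair $(\Lambda',\xi')$ determines the chain, including $\Lambda$.
\end{lemma}

\begin{proof}
Put $\gamma=1$ in the quadratic case and $\gamma=2/3$ in the Hermitian case. There are at least $\ell^{a\gamma}$ neighbors. In the quadratic case, take an isotropic line not orthogonal to $\xi$. Then $\xi'=\ell\xi$ is primitive in the neighbor, and the neighbor along $\xi'$ is $\Lambda$ again. In the Hermitian case, take a plane on which $\xi$ is nondegenerate. Then $\xi'=\xi$ has rank two modulo $\ell$ on the new module, and its kernel recovers the old one. In both cases a proportion $O(1/\ell)$ of the neighbors is excluded, and the length of the marked vector is multiplied by $\ell^\gamma$.

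A step is given by a cocharacter, with weights $1,0,0,-1$ in the quadratic case and $(2/3)^4,(-1/3)^4,-4/3$ in the Hermitian case. Let $r$ be the rank of $\Lambda$. For $0<k<r$, every irreducible constituent of $\wedge^k$ has a weight at least $\gamma$. This is clear in the quadratic case. In the Hermitian case a constituent corresponds to conjugate partitions $\lambda,\lambda'$ of $k$ in the $3\times3$ square, and its top weight is $(k-3\lambda_3)/3+(k-3\lambda_3')/3\ge2/3$. The same holds modulo $\ell$ for large $\ell$. So the covolume in any given rational subspace of dimension $k$ grows by at least $\ell^\gamma$, for all but a proportion $O(1/\ell)$ of the neighbors. At each step we require this for the subspaces spanned by the first $k$ minima.

Let $f_k$ be the logarithm of the least covolume in rank $k$. Consider
\[
\max_{0\le k\le r}\big(-f_k-Ck(r-k)\log\ell\big),
\]
with $C$ a large constant. It differs from $\log\alpha$ by $O(\log\ell)$. If it is positive after a step, it is attained at some $k$ where consecutive minima have ratio $\gg\ell^{2C}$. The corresponding subspace was then also minimal before the step, so the maximum has decreased by at least $\gamma\log\ell$. Take the least $n$ divisible by three with $\ell^{\gamma n}\ge1/\delta$. Since $n=o(\ell)$, there are $\gg\ell^{a\gamma n}$ chains.
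\end{proof}

\subsection{Equidistribution in the spinor model}
Let $\widehat\sZ$ be the variety of points of $\sZ$ with a lift of the frame to $\widehat E(Q)$. The group $\widehat G=G\ltimes\Hom(E,V)$ acts on it, and we put $\widehat P=P\ltimes\Hom(E,V)$. Let $\Sigma$ be a finite set of places containing the special ones. Write $\zed_\Sigma$ for the $\Sigma$-integers and $\bQ_\Sigma=\prod_{v\in\Sigma}\bQ_v$.

We use two theorems on periodic orbits of $H=\SO(2,2)^\circ$ in a fixed congruence quotient.

First, a sequence of such orbits which does not escape to infinity equidistributes, unless infinitely many of the associated $\bQ$-groups are conjugate under the lattice into one proper $\bQ$-subgroup \cite{MS95}.

Second, suppose that the ambient group is semisimple and that $H$ has finite centralizer. Then no mass escapes. For each large $V_0$, an orbit lies in a periodic orbit of volume at most $V_0$ of an intermediate group, and the two averages of a smooth function differ by at most $V_0^{-c}$ times a fixed Sobolev norm \cite[Theorem 1.3]{EMV}. The volume of an intermediate orbit is bounded below by a constant times a positive power of the least height of a lattice conjugate of its rational Lie algebra \cite[\S17]{EMV}.

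\begin{proposition}\label{linnik}
Let $f\ge0$ be smooth and compactly supported on the part of $\widehat\sZ(\bQ_\Sigma)$ where $d\ne0$ at each place and $Q$ has signature $(2,2)$. As $Z\to\infty$,
\[
\sum_{z\in\widehat\sZ(\zed_\Sigma)}f(z/Z)\sim Z^{10}\prod_{p\notin\Sigma}\vol\sZ(\zed_p)\int f,
\]
where the dilation acts at the real place. The same holds on $\sZ$. There it holds uniformly for the translates of $f$ by $g\in G(\bQ_\Sigma)$ with $\|g_\infty\|\le Z^{c}$ and with finite part in a fixed compact set, for an absolute constant $c>0$.
\end{proposition}

\begin{proof}
By approximation from above and below, we may assume that $f(z)=\int\varphi(g)\beta(gz)\,dg$, with $\varphi$ and $\beta$ smooth, nonnegative and compactly supported. The sum is then the integral of the periodization of $\varphi$ against the measure
\[
\nu=\sum_z\beta(gz/Z)\,dg\quad\text{on}\quad\widehat G(\bQ_\Sigma)/\widehat G(\zed_\Sigma).
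\]
By strong approximation we may work on a fixed real congruence quotient. There $\nu$ is a positive combination of bounded translates of periodic $H$-orbits. Their $\bQ$-groups are the stabilizers $\SO(Q)$, and $|d|\asymp Z^4$ with bounded $\Sigma$-part.

Consider a proper connected group containing $\SO(Q)$. As $\SO(Q)$-modules,
\[
\mathfrak{sl}_4=\mathfrak{so}_4\oplus(3\boxtimes3),\qquad
\mathfrak{so}_{10}=((3\oplus7)\boxtimes1)\oplus(1\boxtimes(3\oplus7))\oplus(5\boxtimes5).
\]
In particular the centralizer in $G$ is finite. If the projection to $\SL_4$ is proper, the group fixes $Q$. If the projection to $\Spin_{10}$ is proper, it commutes with the involution $*$ which is $\pm1$ on the two summands of the vector representation. Otherwise it surjects onto $G$. Since $\Hom(E,V)$ is irreducible, it is then a Levi subgroup of $\widehat G$, and it commutes with the projection of $\widehat E(Q)$ onto harmonic cubics.

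Each of these three tensors has height $\gg|d|^{c}$, up to scalars and in every integral frame. For $Q$ this holds because it is primitive outside $\Sigma$. For $p\notin\Sigma$, the computation \eqref{Elocal} shows that the harmonic projection has norm $|d|_p^{-1}$. It also shows that $*$, which exchanges the two weight spaces of $\SO_2$, has norm $|d|_p^{-1/2}$.

By the first theorem, $\nu$ divided by its mass tends to Haar measure. There is no escape, since the fibers over the quotient of $G$ are compact. By the second, on the quotient of $G$ the convergence holds with a power saving in $Z$. Translating $f$ only translates $\varphi$, which multiplies its Sobolev norm by $\|g\|^{O(1)}$. This gives the uniformity.

To find the mass, test $\nu$ against a compactly supported function of the $\SL_4$ component. Every $Q\in\sQ(\zed_\Sigma)$ with a real spin frame has one over $\zed_\Sigma$, by the Hasse principle and strong approximation for $\Spin_{10}$. So the sum over frames unfolds, and what remains is a smooth count of forms $Q\in\sQ(\zed_\Sigma)$ of size $Z$. The complement of $\sQ$ has codimension three, so by Ekedahl's sieve \cite{E91} these forms have density $\prod_{p\notin\Sigma}\vol\sQ(\zed_p)$. The formula follows, since the groups involved have Tamagawa number one.
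\end{proof}

\section{Orbital integrals}

A shortest vector of $T$ may satisfy $I(v)=0$. We begin with the local volumes needed in that case.

\begin{lemma}\label{leray}
In the Hermitian model, compact subsets of $\sP(\bQ_v)$ have finite $\mu_0$-measure. For large $p$, the points of $\sP(\zed_p)$ with $d=0$ which do not reduce into $\sM^\circ$ have $\mu_0$-measure $O(1/p)$.
\end{lemma}

\begin{proof}
Take an $S_6$-equivariant resolution of the cone $I=0$. The form $dv_0/dI$ is regular on it, since the singularities are canonical. This proves the first claim.

Let $K_p$ have inertia group of order $m$. A vector with integral coordinates lifts to a Galois equivariant point of the resolution, whose reduction is fixed by inertia. A component of the fixed locus of codimension $k$ has $O(p^{4-k})$ possible reductions. Diagonalizing inertia on local coordinates shows that each residue disc has measure $O(p^{k-4-k/m})$. So the integral vectors have $dv_0/dI$-measure $O(1)$, and $O(p^{-1/m})$ if $m>1$. If $m=1$, those with singular reduction have measure $O(1/p)$.

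The residue of $dD\wedge dv$ along $d=0$ is $D^{-1/2}dD\wedge dv_0/dI$. So a monogenic order $R\subset K_p$ contributes $O(|D(R)|_p^{1/2})$ times the measure just estimated. This settles the orders with $p^2\nmid D(R)$, and the $O(1)$ maximal orders. In a monogenic order, a proportion $1-O(1/p)$ of the elements are generators. Each element of $O_p$ generates at most one order, so $\sum_{R\ne O_p}[O_p:R]^{-1}\ll1/p$ over monogenic $R$. This settles the rest.
\end{proof}

For a type $(w,t)$ put $\Psi(y)=\sum_i(y-w_i)_+$, and define
\begin{align*}
A&=-5w_5+\sum_{j<k}(t_j+t_k-w_5)_++3\Big(w_1+\frac{w_5}4\Big)+\sum_{i\le4}\Big(-w_i-\frac{w_5}4\Big)_+,\\
B_0&=t_1-2t_5+\sum_{j\ne1}\Psi(t_1+t_j),\\
B_k&=t_1+4t_k+\sum_{j\ne k}\Psi(t_k+t_j)-7\Big(t_5+\frac{2t_k}3\Big)+\Psi\Big(\frac{t_k}3\Big)+\sum_{j\ne k}\Big(-t_j-\frac{2t_k}3\Big)_+,
\end{align*}
the last for $k=1,2$.

\begin{proposition}\label{bounds}
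The number of $S_6$ fields with $|D|\asymp X$ and type $(w,t)$ is
\[
\ll X^{1+\epsilon}\exp\min\big(A,\ \max(B_0,B_1),\ B_2\big).
\]
\end{proposition}

\begin{proof}
We add a primitive vector to each field in one of three ways. In the spinor model, let $\omega$ vanish on the first four minima of $W$. In the Hermitian model, let $v_1,v_2$ be the first two vectors of a reduced basis of $T$. For $k=1$ take $v=v_1$, treating $d\ne0$ and $d=0$ separately. For $k=2$ take all $v=v_2+mv_1$ with $|m|\le5e^{t_2-t_1}$ and $d\ne0$. By Lemma \ref{irred} there are $\gg e^{t_2-t_1}$ of these. In all cases we get rational points of $\sM^\circ$, and in the spinor model $d\ne0$ since $K$ is a field.

\emph{Step 1: the adelic set.} Let $\mathscr F=G/P$ be the cone of decomposable $5$-vectors or pure spinors. Since $P$-torsors over fields and over $\zed_p$ are trivial, each marked field gives a $G(\bQ)$-orbit of pairs $(z,f)\in\sZ(\bQ)\times\mathscr F(\bQ)$, with trivial stabilizer. We choose $g\in G(\bA)$ by taking local frames. At a large prime take an integral frame, so that $g_pz\in\sP(\zed_p)$. At a special prime take a frame in a fixed compact subset of $\sP(\bQ_p)$.

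At infinity, first rescale $e$ and the vector so that $|D|=1$ and the vector has length one. Take a frame in a fixed compact set and transport it back. Then $g_\infty z$ lies in the image of that set under a $G$-equivariant automorphism of $\sZ(\bR)$. In the spinor model this is dilation by $X^{1/10}e^{-3w_5/2}$. In the Hermitian model it multiplies $d$ by $\Delta=X^{1/5}e^{4t_k}$. It multiplies the relevant volume by
\[
\mathcal V=Xe^{-15w_5}\ \text{(spinor)},\qquad\mathcal V=\Delta^5\ \text{(Hermitian, $d\ne0$)},\qquad\mathcal V=\Delta^4\ (d=0).
\]
Let $\mathcal B_d\subset\sZ_d(\bA)$ be the set of the resulting points $gz$, thickened by $G(\zed_p)$ at large primes and by a small fixed neighborhood of $1$ at special places. Let $\Xi$ be the space of pairs $(g,z)\in G(\bA)\times\sZ(\bQ)$ with $gz\in\bigcup_d\mathcal B_d$, modulo $G(\bQ)$. We claim that
\begin{equation}\label{mass}
\vol\Xi\ll X^\epsilon\mathcal V.
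\end{equation}

By unfolding, $\vol\Xi\ll\sum_d\mu_d(\mathcal B_d)$. Indeed, a stabilizer $H_z$ is connected and has no characters. Its Tamagawa number times the number of rational orbits in one adelic orbit is at most $|\mathrm{Pic}\,H_z|\le3$ \cite{S81,BR95}.

Suppose first that $d\ne0$. By Lemma \ref{open}, thickening increases a local volume by at most a constant. Scaling the added vector by local units shows that the factor at a special place $v$ is $O(|d|_v^{-1})$, times $\mathcal V$ at infinity. In the same way the factor at a large $p\mid d$ is
\[
\ll|d|_p^{-1}\vol\{m\in\sM(\zed_p):|d(m)|_p=|d|_p\}.
\]
The sum of these volumes over all positive valuations is $O(1/p)$. At a large $p\nmid d$, the set $\sZ_d(\zed_p)$ has volume $1+O(p^{-2})$. Points outside it occur only if $p\mid D$, and add $O(1/p)$. The factors $|d|_v^{-1}$ cancel by the product formula, and $|d|\le X^{O(1)}$ has bounded denominator. So the sum over $d$ is
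\[
\ll\mathcal V(\log X)^{O(1)}\prod_{p\le X^{O(1)}}(1+O(1/p)).
\]
For $d=0$, a marked field fails to reduce into $\sM^\circ$ only at primes dividing $D$ or the nonzero gradient of $I/D$. Their product is at most $X^{O(1)}$, and each costs $O(1/p)$ by Lemma \ref{leray}. This proves \eqref{mass}.

\emph{Step 2: the fibers.} Let $n(g,z)$ be the number of $f$ for which $(g,z,f)$ arises from a marked field after thickening. The number of marked fields is $\ll\int_\Xi n$. The adele $g$ defines a lattice of covolume one in each representation of $G$. The vector $f$ is determined, up to $O(1)$ choices, by its subspace.

Consider the Hermitian model. By the table in the proof of Proposition \ref{herm}, the norm on $J/W$ is that of $v\wedge T$ divided by $|D|^{1/2}$. So up to a common factor $W$ and $J/W$ have minima $e^{w_i}$ and $e^{t_k+t_j}$, $j\ne k$. The mean of the nine exponents is $t_k/3$. For $d\ne0$, Lemma \ref{fiber}(a) gives
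\begin{equation}\label{plain}
\mathcal V\,n\ll X\exp\Big(5t_k+\sum_{j\ne k}\Psi(t_k+t_j)\Big).
\end{equation}
For $d=0$ we gain a further factor $\Delta$, and $\Delta\gg e^{2t_5+4t_1}$ by Lemma \ref{irred}. This gives the exponent $B_0$.

In the spinor model, $V$ has minima $e^{w_i+w_5/4}$, $i\le4$. The spinor has length $\asymp e^{5w_5/4}$, and the covolume of $L$ is comparable to its square. By Proposition \ref{spin}, $L$ has minima $e^{w_5/2-t_j}$. Lemma \ref{fiber}(b) gives
\[
\mathcal V\,n\ll X^{1+\epsilon}\exp\Big(-5w_5+\sum_{j<k}(t_j+t_k-w_5)_+\Big).
\]

\emph{Step 3: the support of $n$.} Assume that $d\ne0$. For each marked field choose a prime $\ell\asymp\log^2X$ not dividing $Dd$. In the Hermitian model we also require that $v$ avoid the ten hyperplanes modulo $\ell$. By Lemma \ref{irred} only $O(\log X)$ primes are excluded. We may fix $\ell$, at a cost of $X^\epsilon$, and take the factor of $\mathcal B_d$ at $\ell$ to be $\sZ_d(\zed_\ell)$.

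A chain of neighbors of length divisible by three is realized by the stabilizer of $z$ in $G(\bQ_\ell)$. So it defines a measure preserving correspondence on $\Xi$. Suppose that Lemma \ref{hecke} applies throughout the support of $n$. Each point of the support starts $\gg\delta^{-a}$ chains. Each point of $\Xi$ ends $\ll X^\epsilon\alpha_0\delta$ of them, since that bounds the number of choices for $\xi'$. Hence the support has volume $\ll X^\epsilon\delta^{a+1}\alpha_0\mathcal V$.

In the spinor model apply this to a shortest vector of $V$. Then $\log\delta=w_1+w_5/4$ and $\log\alpha_0=\sum_{i\le4}(-w_i-w_5/4)_+$, which gives $A$.

In the Hermitian model apply it to a shortest vector $\xi$ of $(J/W)^*\subset J^*$. If $\xi$ had rank one modulo $\ell$, its vanishing on the six matrices $M\varepsilon_i$ would make three columns of $a$ or of $b$ collinear. This is excluded by the choice of $\ell$. We have
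\[
\log\delta=-t_5-\frac{2t_k}3,\qquad\log\alpha_0=\Psi\Big(\frac{t_k}3\Big)+\sum_{j\ne k}\Big(-t_j-\frac{2t_k}3\Big)_+.
\]
So \eqref{plain} may be multiplied by $\delta^7\alpha_0$. If $\delta>1$ this is trivially allowed. Dividing by the multiplicity $e^{t_k-t_1}$ gives $B_k$.
\end{proof}

\section{Proof of Theorem}

We first show that the bounds of Proposition \ref{bounds} cover the whole cusp.

\begin{proposition}\label{tail}
There is $\eta>0$ such that, for $Y\ge1$, the number of $S_6$ fields with $|D|\asymp X$ and $\max_i(|w_i|,|t_i|)\ge\log Y$ is $\ll X^{1+\epsilon}Y^{-\eta}$.
\end{proposition}

\begin{proof}
By homogeneity and compactness it suffices to show that $\min(A,\max(B_0,B_1),B_2)<0$ when $(w,t)\ne0$. The cone of nondecreasing vectors of sum zero is generated by
\begin{gather*}
\varpi_1=(-4,1,1,1,1),\qquad\varpi_2=(-3,-3,2,2,2),\\
\varpi_3=(-2,-2,-2,3,3),\qquad\varpi_4=(-1,-1,-1,-1,4).
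\end{gather*}
Write $w=\sum s_i\varpi_i$ and suppose that $A\ge0$. The terms of $A$ not involving $t$ form a convex function of $w$, with values $-25/2,-25/2,-15,-20$ at the $\varpi_i$. Let $\sigma_m(t)$ be the sum of the $m$ largest of the ten numbers $t_j+t_k$. Then for some $0\le m\le10$,
\[
(\tfrac{25}2+m)s_1+(\tfrac{25}2+2m)s_2+(15+3m)s_3+(20+4m)s_4\le\sigma_m(t).
\]
In particular $t\ne0$. Since $-(w_1+\dots+w_k)=\sum_is_i\min(i,k)(5-\max(i,k))$, we get
\[
-(w_1+\dots+w_k)\le\Omega_k(t):=(5-k)\max_m\frac{\sigma_m(t)}{m+\gamma_k},\qquad(\gamma_k)=(\tfrac{25}2,\tfrac{25}4,5,5).
\]
Therefore
\[
\Psi(y)\le\max(0,\ y+\Omega_1,\ 2y+\Omega_2,\ 3y+\Omega_3,\ 4y+\Omega_4,\ 5y).
\]
Substituting this bound majorizes each $B_k$ by a convex homogeneous function $\bar B_k$ of $t$ alone. The values that we need, rounded upward, are as follows.
\[
\begin{array}{c|cccc|ccc}
t&\Omega_1&\Omega_2&\Omega_3&\Omega_4&\bar B_0&\bar B_1&\bar B_2\\\hline
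\varpi_1&96/37&144/49&24/11&12/11&-6&-0.40&\\
\varpi_2&96/31&144/37&3&3/2&-0.70&-1.61&-1.61\\
\varpi_3&32/13&144/53&2&1&&-3.20&-3.20\\
\varpi_4&32/11&144/41&8/3&4/3&&-2.76&-2.76\\
\varpi_1+4\varpi_3&80/7&40/3&10&5&-7.33&&-0.90\\
\varpi_1+3\varpi_4&104/11&468/41&26/3&13/3&-1.63&&-5.22
\end{array}
\]
Write $t=\sum g_i\varpi_i$. By convexity $\bar B_1<0$ throughout. The cone $g_1\ge g_3/4+g_4/3$ is generated by the four vectors at which $\bar B_0$ is listed, so $\bar B_0<0$ there. The complementary cone is generated by the five vectors at which $\bar B_2$ is listed, so $\bar B_2<0$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We work in the spinor model. Let $\Sigma$ consist of $\infty$ and the primes up to a large number $M$. Let $\sK$ be a set of tuples $(K_v)_{v\in\Sigma}$ of \'etale sextic algebras satisfying the prescribed conditions, and put
\[
c(\sK)=\frac12\sum_{(K_v)\in\sK}\frac1{|\Aut K_\infty|}\prod_{p\le M}\Big(1-\frac1p\Big)\frac{|D(K_p)|_p}{|\Aut K_p|}.
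\]
If $\sK$ contains all allowed tuples, then $c(\sK)$ tends to the constant $c$ of the theorem as $M\to\infty$, by Bhargava's mass formula \cite{B07}. All Euler products over $p>M$ which occur below are $1+O(1/M)$.

For each $K_v$ choose a smooth $\Aut K_v$-invariant function $h_v(\omega)\ge0$ of integral one, compactly supported where $d\ne0$. At finite places let it be supported on primitive vectors. At infinity normalize $d\omega$ by $|D|=1$, and let $h_\infty$ be supported where $Q$ has signature $(2,2)$. This is possible for every $K_\infty$, by making half of the real coordinates of $\omega$ positive. Let $\psi\ge0$ be smooth and compactly supported on $\bR^+$. Define $h$ on $\sM(\bQ_\Sigma)$ by
\[
h=\psi(|D|/X)\,h_\infty(|D|^{1/10}\omega/Y)\prod_{p\le M}h_p(\omega)
\]
if $(K_v)\in\sK$ and $e$ generates $\det(O_p/\zed_p)$ for each $p\le M$, and by $h=0$ otherwise. Then
\[
\int h\,|dD\wedge d\omega|=2c(\sK)XY^5\int\psi.
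\]
The factor $2$ corresponds to the two choices of $e$ for each field.

\emph{The upper bound.} Take $Y=X^\delta$ with $\delta>0$ small. By Proposition \ref{tail}, all but $o(X)$ of the fields have $\max(|w_i|,|t_i|)\le\frac14\log Y$. Consider such a field. Call $\omega$ admissible if $Q$ has rank at least three modulo every $p>M$. An admissible $\omega$ gives a $P(\zed_\Sigma)$-orbit in $\sZ(\zed_\Sigma)$.

We claim that the admissible $\omega$ carry a proportion $1+O(1/M)+o(1)$ of the total weight, which is asymptotic to $\psi(|D|/X)Y^5$. The radical of $\omega(xy)$ modulo $p$ is an ideal. So the inadmissible $\omega$ lie modulo $p$ in at most $64$ subspaces of codimension at least two. This handles $p\le Y^{1/2}$, and shows that any one larger prime removes a proportion $O(Y^{-1/2})$. Now regard $d(\omega)$ as a sextic polynomial in the first coordinate for a reduced basis. Its leading coefficient is nonzero, and its discriminant is nonzero for almost all values of the other coordinates. Both have size $X^{O(1)}$. An inadmissible $\omega$ is a multiple root modulo $p$. Apart from the $O(\log X)$ primes dividing the leading coefficient, each such value of the other coordinates thus involves $O(\log X)$ primes, and each excludes at most three residue classes. This proves the claim.

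The function $h$ is obtained from the case $X=Y=1$ by dilating by $Z=X^{1/10}Y^{3/2}$ and rescaling the spinor by $Y^{-5/4}$. The rescaling is effected by an element $a\in G(\bR)$ which normalizes $P$ and has norm $Y^{O(1)}$. So $h(z)$ is a constant multiple of $\int_{P(\bQ_\Sigma)}f(apz/Z)\,dp$, for a fixed $f$ as in Proposition \ref{linnik}. The sum of $h$ over integral orbits is the same multiple of
\[
\int_{P(\bQ_\Sigma)/P(\zed_\Sigma)}\ \sum_{z\in\sZ(\zed_\Sigma)}f(apz/Z)\,dp.
\]
For our fields the successive minima of $V$, and those of $L$, have ratios at most $Y^{O(1)}$. So these fields contribute only where $p$ has a representative of norm $Y^{O(1)}$ with bounded finite part. For small $\delta$, Proposition \ref{linnik} applies uniformly to such $p$. Their contribution is therefore at most $(1+O(1/M)+o(1))\int h$. Letting $M\to\infty$, we obtain
\begin{equation}\label{upper}
\limsup_{X\to\infty}\frac1X\sum_K\psi(|D|/X)\le c\int\psi.
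\end{equation}
In particular there are $O(X)$ fields of type $S_6$ with $|D|\le X$.

\emph{The lower bound.} Let $\phi\ge0$ have compact support, and let $Y$ be large but fixed. Restrict $\sK$ to tuples in which every unramified splitting type occurs. This forces the Galois group to be $S_6$, and still $c(\sK)\to c$ as $M\to\infty$.

A point of $\widehat\sZ(\bQ_\Sigma)$ in the support of $h$ gives local algebras, with bases of $W$ and projective bases of $T$. The maximal orders and resolvent lattices at $p\le M$, with the norms at infinity, then define two shapes. So $h\phi$ is a continuous compactly supported function on $\widehat P(\zed_\Sigma)\backslash\widehat\sZ(\bQ_\Sigma)$. By Proposition \ref{linnik} with $Z=X^{1/10}$, its sum over integral orbits is $(1+O(1/M)+o(1))$ times its integral.

In this integral, the factor $\SL_5$ of $\widehat P$ distributes the shape of $T$ according to Haar measure, independently of the other data. The group $\widehat P$ acts on bases of $W$ through the full stabilizer of $\omega$ in $\SL(W)$. So the remaining integral unfolds to an integral over $\SL_5(\zed_\Sigma)\backslash\SL_5(\bQ_\Sigma)$, weighted by the sum of $h$ over primitive $\omega$. As $Y\to\infty$ this weight is $(1+O(1/M)+o(1))\psi(|D|/X)Y^5$, uniformly on compact sets. For $Y$ large in terms of $M$, the sum over orbits is therefore
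\[
(1+O(1/M)+o(1))\cdot2c(\sK)XY^5\int\psi\int\phi.
\]

By Proposition \ref{spin}, each orbit gives a triple $(R,e,\omega)$, where $R$ is an order in an $S_6$ field and is maximal at all $p\le M$. Distinct orbits give distinct triples. The first shape is that of $R/\zed$, and if $R$ is maximal the second is $\Lambda(T)$. Each order whose shape lies in the given compact set has total weight at most $(2+O(1/M))\psi(|D|/X)Y^5$.

Let $r(m)$ be the largest number of orders of index $m$ in a sextic field. A large prime has $O(1)$ \'etale sextic algebras. So by \eqref{upper} and Lemma \ref{subrings}, the number of nonmaximal orders that occur is
\[
\ll X\sum_{\substack{m>1\\p\mid m\Rightarrow p>M}}\frac{r(m)}{m^2}\ll XM^{-1/8}.
\]
Letting $M\to\infty$, we obtain
\[
\liminf_{X\to\infty}\frac1X\sum_K\psi(|D|/X)\phi(\Lambda(W),\Lambda(T))\ge c\int\psi\int\phi.
\]
This holds for every compactly supported $\phi\ge0$, and \eqref{upper} bounds the total mass. Hence equality holds in the limit for every bounded continuous $\phi$. Approximating the indicator function of $(0,1]$ by functions $\psi$, and using the bound $O(X)$ near $0$, completes the proof.
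\end{proof}

\end{document}
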